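\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,margin=1.17in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{Div}
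\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Uniform Positivity of the $F$-Splitting Ratio]{Uniform Positivity of the $F$-Splitting Ratio and Centers of $F$-Purity of Log Canonical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ajit--Apsley and Luo--Polstra showed that the reductions mod $p$ of a klt singularity have $F$-signature bounded away from zero. We extend this to log canonical singularities, where the $F$-splitting ratio takes the place of the $F$-signature. For large $p$, the reduction of a log canonical pair is $F$-pure at a point as soon as it is $F$-pure at the generic point of the minimal log canonical center through that point. The splitting prime then defines this center, and the $F$-splitting ratio has a positive lower bound independent of $p$. As an application, in a bounded family of pairs the nonzero $F$-splitting ratios are bounded away from zero, simultaneously in all characteristics prime to the index.
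\end{abstract}

\maketitle

\section{Introduction}

Reduction mod $p$ matches klt singularities with strongly $F$-regular ones, and it is expected to match log canonical (lc) singularities with $F$-pure ones. In this article a \textit{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor with $r(K_X+\Delta)$ Cartier for some $r\geq 1$, and \textit{$F$-pure} means sharply $F$-pure. Hara and Watanabe proved that $F$-pure pairs are lc \cite[Theorem 3.3]{HW02}. The other direction is open. It would follow from the weak ordinarity conjecture of \cite{MuS11}, by \cite{Tak13}.

\begin{conjecture}\label{conj:lc}
The reductions of a complex lc pair are $F$-pure over a dense set of closed points of any model.
\end{conjecture}

We study the quantitative side of this correspondence. Let $y$ be a closed point of a pair $(X,\Delta)$ over $\overline{\mathbb{F}}_p$, with $p\nmid r$. For $q=p^e\equiv 1\pmod r$, the \textit{splitting ideal} is
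\[
I_e(y)=\{f\in\O_{X,y}\mid \varphi(F^e_*f)\in\mathfrak{m}_y\text{ for all }\varphi\in\Hom(F^e_*\O_{X,y}((q-1)\Delta),\O_{X,y})\},
\]
and the \textit{splitting number} $a_e(y)$ is its colength. If the pair is $F$-pure at $y$, then $\bigcap_e I_e(y)$ is a prime ideal $\mathcal{P}$, the \textit{splitting prime}. The \textit{$F$-splitting ratio}
\[
r_F(X,\Delta;y)=\lim_{e\to\infty}\frac{a_e(y)}{q^{\dim \O_{X,y}/\mathcal{P}}}
\]
was introduced by Aberbach and Enescu \cite{AE05}. It exists and is positive by \cite{Tuc12} and \cite[Section 4]{BST12}. We set $r_F=0$ at points that are not $F$-pure. At a strongly $F$-regular point $\mathcal{P}=0$ and $r_F$ is the $F$-signature. At every other point the $F$-signature is zero.

Answering \cite[Question 5.9]{CRST18}, Ajit and Apsley \cite[Theorem 1.2(1)]{AA26} and Luo and Polstra \cite{LP26} bounded from below the $F$-signatures of the reductions of a klt pair. Here we remove the klt hypothesis.

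\subsection*{Main Theorem}
Fix a model of a complex pair $(X,\Delta)$ over a finitely generated $\Z$-algebra $\Lambda\subseteq\C$. For a closed point $b\in\Spec\Lambda$, a subscript $b$ denotes the geometric fiber. When $(X,\Delta)$ is lc, its \textit{strata} are $X$ and the lc centers, and we include them in the model.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a complex pair. There are a real number $\vare>0$ and a nonempty open set $U\subseteq\Spec\Lambda$ such that the following hold for all closed points $b\in U$ and $y\in X_b$.
\begin{enumerate}
\item If $(X_b,\Delta_b)$ is $F$-pure at $y$, then $r_F(X_b,\Delta_b;y)\geq\vare$.
\item Suppose $(X,\Delta)$ is lc, and let $W$ be the smallest stratum with $y\in W_b$. Then $(X_b,\Delta_b)$ is $F$-pure at $y$ if and only if it is $F$-pure at the generic point of $W_b$. In this case the splitting prime at $y$ is the ideal of $W_b$, and
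\[
a_e(y)\geq\vare\, q^{\dim W}\qquad\text{for all }q=p^e\equiv 1\pmod r.
\]
\end{enumerate}
\end{theorem}

For a klt pair we have $W=X$, and the condition at the generic point is automatic. Thus Theorem \ref{thm:main} contains \cite[Theorem 1.2(1)]{AA26}.

The lc case does not follow by applying the klt case to $W$. The boundary that $F$-adjunction \cite{Sch09} puts on $W_b$ is in general not the reduction of a divisor in characteristic zero; see \cite{DS17}. Consider, for example, the threefold
\[
x_1^2x_2=x_0(x_0-x_2)(x_0-\lambda x_2),\qquad \lambda\neq 0,1.
\]
Its lc center is the $\lambda$-axis. By Fedder's criterion, the boundary on this axis is $\frac{1}{p-1}$ times the divisor of the Hasse invariant, which is supported on $(p-1)/2$ points. The example also shows that part (2) can fail at any prescribed prime $p\equiv 3\pmod 4$. After the substitution $\lambda=-1+t^p$, the reduction at $p$ is $F$-pure at the generic point of the axis but not at $t=0$.

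We therefore have to control the Hasse invariant of a family uniformly in $p$, including at degenerate fibers and at singular points of the base. The simplest form of what we prove is the following.

\begin{theorem}[cf. Theorem \ref{thm:key}]
Let $Y\to\Spec R$ be a projective surjective morphism from a smooth complex variety to a normal affine variety of dimension $w\geq1$, whose general fiber has $h^0(\omega)=1$. Fix a Noether normalization $\C[t_1,\dots,t_w]\subseteq R$. There is a constant $c$ such that, for all closed points $b$ in a nonempty open subset of $\Spec\Lambda$, the Cartier operator $C$ on $M_b=H^0(Y_b,\omega_{Y_b})$ is either zero or satisfies
\[
C(fM_b)=M_b
\]
for every nonzero polynomial $f$ in $t_1,\dots,t_w$ of degree at most $p/c$.
\end{theorem}

The proof extends $C$ to the whole Gauss--Manin system. There it is surjective by the theorem of Deligne and Illusie, much as in the work of Hara \cite{Har98} and Mehta--Srinivas \cite{MeS97}. We then show that the extension factors through a single irreducible summand of the system. Finally, we integrate by parts to return to holomorphic forms and to remove $f$. Using the Picard--Fuchs equation to control the Hasse invariant goes back to Igusa \cite{Igu58} and Ogus \cite{Ogu01}. Differentiating a polynomial down to a constant, at the cost of a power of a fixed element, is the method of \cite{AA26,LP26}.

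For klt pairs the best bound in all dimensions that we know of is due to Trung and Truong \cite[Corollary B]{TT26}: the lower limit of the $F$-signatures is at least $\widehat{\operatorname{vol}}/(n!\,n^n)$ in dimension $n$. Beyond the klt case, lc centers were known to reduce to centers of $F$-purity \cite{Sch10}. The qualitative part of Theorem \ref{thm:main}(2) was known for plt pairs \cite{Tak08}. Related comparisons on a dense set of primes, conditional on weak ordinarity, appear in \cite{Tak13,BhST17}.

\subsection*{Applications}

\subsubsection*{Bounded Families}
The exceptional primes can be removed from Theorem \ref{thm:main}(1), apart from those dividing $r$, and the pair may vary in a family (Theorem \ref{thm:families}). For hypersurfaces this reads as follows.

\begin{corollary}\label{cor:hyp}
Given $n$ and $m$, there is $\vare>0$ with the following property. For every prime $p$, every $F$-pure closed point of a hypersurface of degree at most $m$ in $\mathbb{A}^n_{\overline{\mathbb{F}}_p}$ has $F$-splitting ratio at least $\vare$.
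\end{corollary}

\subsubsection*{Centers of $F$-Purity}
At large primes, the $F$-pure locus contains no new centers.

\begin{corollary}\label{cor:centers}
Let $(X,\Delta)$ be lc and $b\in U$. The non-$F$-pure locus of $(X_b,\Delta_b)$ is a union of reductions of lc centers. A proper subvariety of $X_b$ that meets the $F$-pure locus is a center of $F$-purity if and only if it is the reduction of an lc center.
\end{corollary}

\subsubsection*{Global Analogue}
Schwede and Smith showed that klt log Fano pairs have globally $F$-regular reductions \cite{SS10}. For lc pairs, we find that a global splitting is decided at a single point.

\begin{corollary}\label{cor:global}
Let $(Y,B)$ be a complex projective lc pair with $-(K_Y+B)$ ample, and let $Z$ be its unique minimal stratum. For all closed points $b$ in a nonempty open subset of $\Spec\Lambda$, the pair $(Y_b,B_b)$ is globally sharply $F$-split if and only if it is $F$-pure at the generic point of $Z_b$.
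\end{corollary}

\subsubsection*{Existence of $F$-Pure Reductions}
Theorem \ref{thm:main}(2) reduces Conjecture \ref{conj:lc} at a point to the generic point of its minimal lc center. Corollary \ref{cor:exist} gives three cases where this settles the conjecture. One of them is that of a $\Q$-Gorenstein lc singularity of any dimension whose minimal lc center has codimension at most three. This extends the case of isolated threefold singularities in \cite{FT13}.

\subsection*{What Remains Open}
We do not prove Conjecture \ref{conj:lc} in general. Our constant $\vare$ is not expressed through a normalized volume, so for klt pairs \cite{TT26} is more precise. We also need $K_X+\Delta$ to be $\Q$-Cartier. Without this hypothesis, Theorem \ref{thm:main}(1) and \cite[Theorem 1.2(2)]{AA26} would together imply that strongly $F$-regular type singularities are of klt type, which is \cite[Conjecture 1.1]{AA26}.

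\subsection*{Conventions}
A statement holds \textit{for general $b$} if it holds at all closed points of a nonempty open subset of $\Spec\Lambda$. By Chevalley's theorem we may enlarge $\Lambda$ when proving such a statement. We assume that $\Lambda$ is smooth over $\Z$, and that the finitely many objects chosen over $\C$ are defined over it. By generic freeness, the coherent sheaves, cohomology modules, kernels and cokernels among these objects commute with reduction for general $b$. Constants never depend on $b$.

\section{The Cartier Operator in a Family}

This section contains the Hodge-theoretic part of the argument, leading to Theorem \ref{thm:key}. We write $C$ for the Cartier operator on rational top forms. It satisfies $C(f^p\xi)=fC(\xi)$, kills exact forms, and preserves regular forms on a smooth variety.

\begin{notation}\label{not:family}
Let $R$ be a normal finitely generated $\C$-domain of dimension $w\geq 1$. We fix the following:
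\begin{enumerate}
\item a Noether normalization $P=\C[t_1,\dots,t_w]\subseteq R$, with $\partial_l=\partial/\partial t_l$ and $dt=dt_1\wedge\dots\wedge dt_w$;
\item a projective surjective morphism $Y\to\Spec R$ from a smooth variety of dimension $n=w+k$, whose fibers may be disconnected, and the module $M=H^0(Y,\omega_Y)$;
\item a nonzero $h\in P$ such that $R^\circ=R[1/h]$ is \'etale over $P$ and $Y^\circ=Y\setminus V(h)$ is smooth over $R^\circ$.
\end{enumerate}
Blowing up over $V(h)$ does not change $M$, so we assume that $\Div_Y(h)$ has simple normal crossing support $D$. Let $H=H^k_{\mathrm{dR}}(Y^\circ/R^\circ)$, with Hodge filtration $\Fil$ and Gauss--Manin derivatives $\nabla_1,\dots,\nabla_w$. Wedging with $dt$ identifies $\Fil^kH$ with $M[1/h]$.
\end{notation}

For general $b$, the relative Hodge cohomology of $Y^\circ_b$ is locally free and the Hodge spectral sequence degenerates. The conjugate filtration on $H_b$ is then horizontal and commutes with base change \cite[Sections 2.3 and 3]{Kat72}. Its last quotient is a horizontal map
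\[
\rho\colon H_b\longrightarrow F^*\Fil^kH_b,
\]
where the target has its canonical connection. Define $\Phi$ by $C(f\,dt)=\Phi(f)\,dt$. Composing $\rho$ with $f\otimes v\mapsto\Phi(f)v$ gives an additive map $\kappa\colon H_b\to\Fil^kH_b$. Since $\Phi\circ\partial_l=0$, we have
\begin{equation}\label{eq:kappa}
\kappa(f^pv)=f\kappa(v),\qquad \kappa\circ\nabla_l=0.
\end{equation}
Suppose $v$ is represented by a \v{C}ech--de Rham cocycle whose component of \v{C}ech degree zero consists of relative $k$-forms $\xi_a$. Computing in \'etale coordinates that extend $t_1,\dots,t_w$ shows that $\kappa(v)$ is the top form given locally by $C(dt\wedge\xi_a)$. In particular $\kappa=C$ on $M_b$.

\subsection*{A Surjectivity Statement}
The operator $C$ may vanish on $M_b$. Its extension $\kappa$ always reaches all of $M_b$, with room to spare.

\begin{proposition}\label{prop:surj}
There are a finitely generated $R$-submodule $L\subseteq H$ and a number $\eta>0$ such that, for general $b$,
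\[
M_b\subseteq\kappa(h^NL_b)\qquad\text{for }0\leq N\leq\eta p.
\]
\end{proposition}

\begin{proof}
For $N\geq0$, consider the complex $\Omega_N^\bullet=h^N\Omega^\bullet_Y(\log D)(-D)$ of rational forms. Its top term is $h^N\omega_Y$. Applying $C$ to the component of \v{C}ech degree zero of a cocycle defines a map
\[
C\colon\HH^n(Y_b,\Omega^\bullet_{N,b})\longrightarrow M_b.
\]
Let $m\geq1$ bound the coefficients of $\Div_Y(h)$. We first check that this map is surjective when $mN\leq p-1$. In that range $\Omega^\bullet_{N,b}$ contains $\Omega^\bullet_{Y_b}(\log D)(-pD)$, whose Frobenius pushforward is $F_*\Omega^\bullet_{Y_b}(\log D)\otimes\O(-D)$. The pair $(Y_b,D_b)$ lifts to Witt vectors of length two, and we may assume $p>n$. Hence this pushforward is the direct sum of its shifted cohomology sheaves \cite[Section 4.2]{DI87}. Its $\HH^n$ therefore surjects onto the global sections of its top cohomology sheaf, which $C$ identifies with $\omega_{Y_b}$.

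Next, let $G^a\Omega_N^\bullet$ consist of the forms whose restriction to $Y^\circ$ lies in $\Omega^a_{R^\circ}\wedge\Omega^{\bullet-a}_{Y^\circ}$. We have $G^a\Omega^\bullet_N=h^NG^a\Omega^\bullet_0$ and $G^{w+1}=0$. The graded pieces are complexes of coherent sheaves with $R$-linear differentials. Thus
\[
E^{a,j}=\HH^{a+j}(Y,\gr^a_G\Omega_0^\bullet)
\]
is a finitely generated $R$-module, and $E^{a,j}[1/h]=\Omega^a_{R^\circ}\otimes H^j_{\mathrm{dR}}(Y^\circ/R^\circ)$. Spread out the filtration and reduce it. For general $b$ and every $N$, we obtain a spectral sequence
\[
E_1^{a,j}(N,b)\cong E^{a,j}_b\ \Longrightarrow\ \HH^{a+j}(Y_b,\Omega^\bullet_{N,b}).
\]
The transition map from $N+1$ to $N$ is multiplication by $h$ on the first page.

Let $\ell$ be the \v{C}ech $1$-cocycle of closed $1$-forms obtained by applying $d\log$ to the transition functions of an ample line bundle on $Y$. Cup product with $\ell$ acts on these spectral sequences with bidegree $(0,2)$. By hard Lefschetz, $\ell^i\colon E^{a,k-i}\to E^{a,k+i}$ becomes an isomorphism after inverting $h$. Its kernel and cokernel are therefore killed by a fixed power of $h$, and the same power works for general $b$.

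Take the product of the spectral sequences over all such $b$. Regard it as a spectral sequence in the abelian category of inverse systems $(A_N)$, modulo the Serre subcategory of systems for which there is an $s$ with $A_{N+s}\to A_N$ zero for all $N$. In this category the maps $\ell^i$ are isomorphisms on $E_1$, and hence on $E_2$.

Deligne's argument \cite{Del68} now gives degeneration at $E_2$. Indeed, suppose $E_\mu=E_2$ for some $\mu\geq2$. The differential $d_\mu$ sends the primitive part $\ker\ell^{i+1}\subseteq E_2^{a,k-i}$ into $E_2^{a+\mu,k-i-\mu+1}$, where $\ell^{i+1}$ is injective. So $d_\mu$ vanishes on primitive parts, and by the Lefschetz decomposition it vanishes everywhere.

For $a<w$ we have $n-a>k$, so $\ell$ maps onto $E_\infty^{a,n-a}$. Therefore $\HH^n=G^w\HH^n+\ell\,\HH^{n-2}$ in the quotient category. Explicitly, there is an $s$, independent of $N$ and $b$, such that the image of $\HH^n(\Omega^\bullet_{N+s,b})$ in $\HH^n(\Omega^\bullet_{N,b})$ lies in
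\[
G^w\HH^n(\Omega^\bullet_{N,b})+\ell\,\HH^{n-2}(\Omega^\bullet_{N,b}).
\]
The map $C$ kills the second summand, because a cup product with $\ell$ has no component of \v{C}ech degree zero. Let $L$ be the image of $E^{w,k}$ in $H$. By the \v{C}ech description of $\kappa$, the map $C$ sends the first summand into $\kappa(h^NL_b)$. Hence $M_b\subseteq\kappa(h^NL_b)$ whenever $m(N+s)\leq p-1$. For large $p$ we can take $\eta=1/(2m)$.
\end{proof}

\subsection*{Simple Quotients}
By \cite[1.12 and Proposition 1.13]{Del87}, there is a decomposition of complex variations of Hodge structure
\begin{equation}\label{eq:decomp}
H=\bigoplus_iV_i\otimes U_i,
\end{equation}
where the $V_i$ have irreducible and pairwise non-isomorphic monodromy, and the $U_i$ are constant. The horizontal endomorphisms of $H$ form the algebra $\cA=\prod_i\End(U_i)$. They are algebraic because the Gauss--Manin connection is regular, so \eqref{eq:decomp} is algebraic as well. We number the Hodge filtration of $V_i$ so that $\Fil^kV_i\neq0=\Fil^{k+1}V_i$. Then $\Fil^1U_i=0$ and
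\begin{equation}\label{eq:top}
\Fil^kH=\bigoplus_i\Fil^kV_i\otimes\Fil^0U_i.
\end{equation}

\begin{definition}
A \textit{simple quotient} of $H_b$ is a map $\beta\colon H_b\to V_{i,b}$ obtained by projecting to one summand of \eqref{eq:decomp} and applying $\mathrm{id}\otimes u$, for a nonzero linear form $u$ on $U_{i,b}$. It is \textit{active} if $\beta(M_b)\neq0$, that is, if $u$ is nonzero on $\Fil^0U_{i,b}$.
\end{definition}

The decomposition \eqref{eq:decomp} need not respect the conjugate filtration mod $p$. The next statement is the substitute we need.

\begin{proposition}\label{prop:factor}
For general $b$ and every active simple quotient $\beta\colon H_b\to V_{i,b}$, there is a simple quotient $\beta'\colon H_b\to V_{j,b}$ such that $\beta\kappa$ vanishes on $\ker\beta'$. Moreover, $\rank V_j=\rank V_i$.
\end{proposition}

\begin{proof}
We use the following facts about a smooth projective scheme $T$ over $\overline{\mathbb{F}}_p$ whose Hodge spectral sequence degenerates. Its de Rham cohomology has an increasing conjugate filtration $\Con$, and the inverse Cartier isomorphism gives $p$-linear bijections $\gamma\colon\gr^a_{\Fil}\to\gr_a^{\Con}$. These structures are compatible with pullbacks, cup products and Poincar\'e duality; see \cite[Section 2.3]{Kat72} and \cite[Section 9]{PWZ15}.

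Let $Z$ be a smooth projective compactification of $Y^\circ\times_{R^\circ}Y^\circ$. Restriction to the fibers, the K\"unneth projection and Poincar\'e duality give a map
\[
\res\colon H^{2k}_{\mathrm{dR}}(Z)\longrightarrow\End(H).
\]
Its image is $\cA$ by the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del71}. On each fiber it is a morphism of Hodge structures, up to a twist, so it maps $\Fil^{k+a}$ onto $\Fil^a\cA$. Both statements persist for general $b$.

Let $y$ be a closed point of $\Spec R^\circ_b$, and view $\cA_b$ inside $\End(H_y)$ with the induced conjugate filtration. The map $\res$ sends $\Con_{k+a}$ into $\Con_a\cA_b$, and on graded pieces it commutes with $\gamma$. So the image of $\gr^{\Con}\res$ is $\gamma(\gr_{\Fil}\cA_b)$. This space has dimension $\dim\cA_b$, and hence it is all of $\gr^{\Con}\cA_b$. It follows that $\Con_a\cA_b=\res(\Con_{k+a})$, and that
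\[
\gamma\colon\gr_{\Fil}\cA_b\longrightarrow\gr^{\Con}\cA_b
\]
is a ring isomorphism. The filtration and the isomorphism are both induced from $Z_b$, so they do not depend on $y$.

Write $\beta=\mathrm{id}\otimes u$ and choose $z\in\Fil^0U_{i,b}$ with $u(z)=1$. Let $\bar\iota\in\gr^0_{\Fil}\cA_b$ be the rank one idempotent that acts by $x\mapsto u(x)z$ on $\gr^0U_{i,b}=\Fil^0U_{i,b}$, and by zero on all other graded pieces and all other summands. Then $\beta\bar\iota=\beta$ on $\Fil^kH_b$. The ideal $\Con_{-1}\cA_b$ of $\Con_0\cA_b$ is nilpotent, so $\gamma(\bar\iota)$ lifts to an idempotent $\iota\in\Con_0\cA_b$.

An idempotent operator that preserves a filtration has the same rank as its associated graded. Applied to the operator $x\mapsto\iota x\iota$ on $\cA_b$, this gives
\[
\dim\iota\cA_b\iota=\dim\bar\iota(\gr_{\Fil}\cA_b)\bar\iota=1.
\]
So $\iota$ is a rank one idempotent in a single factor $\End(U_{j,b})$. Its kernel on $H_b$ is therefore the kernel of a simple quotient $\beta'\colon H_b\to V_{j,b}$. Applying the same remark to $\iota$ acting on $H_y$ gives $\rank V_j=\rank V_i$.

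Finally, the fiber of $\rho$ at $y$ is the linearization of the map
\[
\rho_y\colon H_y\longrightarrow\gr_k^{\Con}H_y\xrightarrow{\ \gamma^{-1}\ }\Fil^kH_y.
\]
We have $\rho_y\iota=\bar\iota\rho_y$, and so $\beta\rho_y\iota=\beta\rho_y$. Since this holds at every $y$, the map $(F^*\beta)\rho$ vanishes on $\ker\iota$. Hence so does $\beta\kappa$.
\end{proof}

\subsection*{Integration by Parts}
We now move from $\kappa$ back to $C$.

\begin{lemma}\label{lem:step}
There is a constant $A\geq1$ with the following property for general $b$. Let $\beta,\beta'$ be as in Proposition \ref{prop:factor}, assume that $\beta'$ is active too, and let $f\in P_b$ be nonzero.
\begin{enumerate}
\item There is a nonzero $f'\in P_b$ with $\deg f'\leq A(1+\frac1p\deg f)$ and $\beta(f'M_b)\subseteq\beta C(fM_b)$.
\item If $\deg f\leq p/A$, then $\beta C(fM_b)=\beta(M_b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
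Enlarge the module $L$ of Proposition \ref{prop:surj} so that $L=\bigoplus L_i\otimes U_i$, with $L_i$ finitely generated and $L_i[1/h]=V_i$. Choose finitely generated $R$-modules $M_i\subseteq\Fil^kV_i$ with $M_i[1/h]=\Fil^kV_i$ and $M_i\otimes\Fil^0U_i\subseteq M$. Since $V_i$ is irreducible, it is generated by the iterated derivatives of $M_i$. So there are integers $s\geq1$ and $\nu\geq0$ such that, for all $l$ and $i$,
\[
h^s\partial_lR\subseteq R,\qquad h^s\nabla_lL\subseteq L,\qquad h^sL_i\subseteq\sum_{|\alpha|\leq\nu}R\,\nabla^\alpha M_i.
\]
These inclusions can be checked on generators, so they hold for general $b$. Put $s_1=s(\nu+1)$ and $Q=f^{\nu+1}$. We claim that
\begin{equation}\label{eq:back}
\beta\kappa(h^{s_1}QL_b)\subseteq\beta C(fM_b).
\end{equation}

Write $\beta'=\mathrm{id}\otimes u'$. As $\beta'$ is active, there is $z\in\Fil^0U_{j,b}$ with $u'(z)=1$. Each $v\in L_b$ is congruent to $\beta'(v)\otimes z$ modulo $\ker\beta'$. Hence $\beta\kappa(h^{s_1}Qv)$ is a sum of terms
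\[
\beta\kappa\bigl(h^{s\nu}Qg\,\nabla^\alpha(x\otimes z)\bigr)=\pm\,\beta\kappa\bigl(\partial^\alpha(h^{s\nu}Qg)\,x\otimes z\bigr)
\]
with $g\in R_b$, $x\in M_{j,b}$ and $|\alpha|\leq\nu$. The equality comes from \eqref{eq:kappa}. Here $\partial^\alpha(h^{s\nu}f^{\nu+1}g)\in fR_b$ and $x\otimes z\in M_b$, which proves \eqref{eq:back}.

Applying \eqref{eq:kappa} to $\nabla_l(h^{N+s}Q'v)$ gives, for every $Q'\in P_b$ and $N\geq0$,
\begin{equation}\label{eq:parts}
\kappa\bigl(h^{N+s}(\partial_lQ')L_b\bigr)\subseteq\kappa(h^NQ'L_b).
\end{equation}
Write $Q=\sum_\alpha Q_\alpha^pt^\alpha$ with $0\leq\alpha_l<p$, and choose $\alpha$ with $Q_\alpha\neq0$ and $|\alpha|$ maximal. Then $\partial^\alpha Q=\alpha!\,Q_\alpha^p$, and $\alpha!\neq0$. Combining \eqref{eq:back} with $|\alpha|$ applications of \eqref{eq:parts}, we obtain
\begin{equation}\label{eq:combined}
Q_\alpha\cdot\beta\kappa(h^{s_1+s|\alpha|}L_b)\subseteq\beta C(fM_b).
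\end{equation}

We have $s_1+s|\alpha|\leq p(s_1+sw)$ and $M_b\subseteq\kappa(L_b)$. So for $A$ large, (1) holds with $f'=Q_\alpha h^{s_1+sw}$. Now suppose $\deg f\leq p/A$. If $A$ and $p$ are large enough, then $Q_\alpha$ is a constant and $s_1+s|\alpha|\leq\eta p$. Proposition \ref{prop:surj} and \eqref{eq:combined} give $\beta(M_b)\subseteq\beta C(fM_b)$. The other inclusion holds because $C(M_b)\subseteq M_b$.
\end{proof}

\begin{theorem}\label{thm:key}
In the setting of Notation \ref{not:family}, there is a constant $c\geq1$ with the following property for general $b$. Let $e\geq1$, and let $\beta$ be a simple quotient with $\beta C^e(M_b)\neq0$. Then
\[
\beta C^e(fM_b)=\beta(M_b)
\]
for every nonzero $f\in P_b$ of degree at most $(p/c)^e$.
\end{theorem}

\begin{proof}
Starting from $\beta_0=\beta$, use Proposition \ref{prop:factor} to define $\beta_{l+1}=\beta_l'$. By induction, $\beta C^l$ vanishes on $M_b\cap\ker\beta_l$. For $l\leq e$ we have $\beta C^l(M_b)\neq0$, so $\beta_l$ is active and the construction can continue up to $\beta_e$.

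Let $f_0=f$. For $1\leq l\leq e-1$, let $f_l$ be the polynomial given by Lemma \ref{lem:step}(1) for $\beta_{e-l}$ and $f_{l-1}$. On $M_b$ the map $\beta C^{e-l}$ factors through $\beta_{e-l}$, so
\[
\beta C^e(f_0M_b)\supseteq\beta C^{e-1}(f_1M_b)\supseteq\dots\supseteq\beta C(f_{e-1}M_b).
\]
Take $c=2A$ and $p\geq4A^2$. Then
\[
\deg f_{e-1}\leq(A/p)^{e-1}\deg f+2A\leq \frac{p}{2A}+2A\leq\frac pA,
\]
and Lemma \ref{lem:step}(2) finishes the proof.
\end{proof}

\section{Log Canonical Centers and Uniform Lower Bounds}

We now prove Theorem \ref{thm:main}. Taking residues turns the splitting of an lc pair along its minimal center into a Cartier operator, to which Theorem \ref{thm:key} applies. We use that theorem only for one bounded value of $e$, and a degree estimate handles the larger values.

\subsection*{Residues}
Let $(X,\Delta)$ be a complex lc pair. Every closed point $x$ lies on a unique minimal stratum $W$, and $W$ is normal at $x$ \cite[Theorem 9.1]{Fuj11}.

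\begin{notation}\label{not:local}
Shrink $X$ around $x$ so that $X$ is affine, $W$ is normal, every stratum contains $W$, and there is a rational $r$-canonical form $\sigma$ with $\Div(\sigma)=-r\Delta$. Put $w=\dim W$.

Let $(X',\Delta')\to(X,\Delta)$ be a projective dlt modification \cite[Theorem 1.34]{Kol13}. Among its strata that map onto $W$, let $E$ be one of smallest dimension, and put $k=\dim E-w$. Then $E$ contains no smaller stratum. By \cite[4.16--4.19]{Kol13}, the variety $E$ is normal, and at its generic point we can write
\begin{equation}\label{eq:sigma}
\sigma=a\,\bigl(d\log y_1\wedge\dots\wedge d\log y_m\wedge dz\bigr)^{r}.
\end{equation}
Here $(y,z)$ are \'etale coordinates, $E=V(y_1,\dots,y_m)$, and $a$ is a unit. By the same reference, the residue $\sigma_E=a|_E(dz)^r$ has divisor $-r\Delta_E$, where $\Delta_E\geq0$ and $(E,\Delta_E)$ is klt. Set $R=H^0(E,\O_E)$. This is a normal domain, finite over $\O(W)$.

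Adjoin to $\C(E)$ an $r$-th root of $a|_E$. The Galois group $\Gamma$ of this extension is a subgroup of $\mu_r$. Let $Y$ be a $\Gamma$-equivariant projective resolution of the normalization of $E$ in the extension. It carries a rational top form $\omega$ with $\omega^r=\sigma_E$, on which $\Gamma$ acts by a character $\chi$.
\end{notation}

If $w\geq1$, we choose a Noether normalization $P\subseteq\O(W)$ and apply Notation \ref{not:family} to $Y\to\Spec R$.

\begin{lemma}\label{lem:eigen}
Assume $w\geq1$. The $\chi$-eigenspace of $M$ is $R\omega$. If $M'$ is the sum of the other eigenspaces, then for general $b$ there is a simple quotient $\beta$ that kills $M'_b$ and is injective on $R_b\omega$.
\end{lemma}

\begin{proof}
The rational $\chi$-eigenforms are the forms $f\omega$ with $f\in\C(E)$. Let $G$ be a prime divisor over $Y$, lying above a divisor $G_0$ over $E$ with ramification index $\mu$. The ramification formula gives
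\[
1+\ord_G(f\omega)=\mu\bigl(A_{(E,\Delta_E)}(G_0)+\ord_{G_0}f\bigr),
\]
where $A_{(E,\Delta_E)}$ is the log discrepancy. All log discrepancies are positive, so $\omega$ is regular. For divisors on $E$ they are at most $1$, so regularity of $f\omega$ forces $f\in R$.

The projector onto the $\chi$-eigenspace of $H$ is horizontal and preserves the Hodge filtration. It therefore acts on \eqref{eq:top} through idempotents of the spaces $\Fil^0U_i$. Its image in $\Fil^kH$ has rank one, so exactly one of these idempotents is nonzero, and that one has the form $v\mapsto u(v)z$. Extend $u$ to $U_i$ and take $\beta=\mathrm{id}\otimes u$.
\end{proof}

Fix a general $b$, and let $e_0\leq r$ be the order of $p$ modulo $r$. From now on $e$ is a positive multiple of $e_0$ and $q=p^e$. Define
\begin{equation}\label{eq:phi}
\varphi_e(f)=C^e\bigl(f\,\sigma^{(1-q)/r}\tau^q\bigr)/\tau,
\end{equation}
where $\tau$ is any nonzero rational top form on $X_b$. The result does not depend on $\tau$. By duality for Frobenius, $\varphi_e$ generates $\Hom(F^e_*\O_{X_b}((q-1)\Delta_b),\O_{X_b})$ over $F^e_*\O_{X_b}$, and it is an iterate of $\varphi_{e_0}$; see \cite[Section 3]{Sch09}. So the pair is $F$-pure exactly where $\varphi_{e_0}$ is surjective, and
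\begin{equation}\label{eq:Ie}
I_e(y)=\{f\mid\varphi_e(f\O_{X_b,y})\subseteq\mathfrak{m}_y\}.
\end{equation}
Formula \eqref{eq:phi} with $\sigma_E$ in place of $\sigma$ defines a map $\psi_e$ on the function field of $E_b$. Computing on the separable cover $Y_b$ with $\tau=\omega$ gives
\begin{equation}\label{eq:psi}
C^e(f\omega)=\psi_e(f)\,\omega.
\end{equation}

\begin{lemma}\label{lem:residue}
For general $b$, the map $\varphi_e$ preserves the ideal of $W_b$, and the induced map $\bar\varphi_e$ on $\O(W_b)$ is the restriction of $\psi_e$. If $f\in\O(W_b)$ and $1\in\psi_e(fR_b)$, then $1\in\bar\varphi_e(f\O(W_b))$.
\end{lemma}

\begin{proof}
Let $f\in\O(X_b)$. In the coordinates of \eqref{eq:sigma}, expand $fa^{(1-q)/r}=\sum c_{\alpha,\alpha'}^q\,y^\alpha z^{\alpha'}$, with all exponents less than $q$. Then $\varphi_e(f)$ is the coefficient with $\alpha=0$ and $\alpha'=(q-1,\dots,q-1)$. Setting $y_1=\dots=y_m=0$ gives $\varphi_e(f)|_{E_b}=\psi_e(f|_{E_b})$. Since $E_b$ dominates $W_b$, the first assertion follows.

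Let $K=\Frac\O(W_b)$ and $K'=\Frac R_b$. For general $b$ the degree $[K':K]$ is prime to $p$, so $K'$ is spanned by the products $fg^q$ with $f\in K$ and $g\in K'$. On such a product, the field trace satisfies
\[
\tr\psi_e(fg^q)=\bar\varphi_e(f)\tr(g)=\bar\varphi_e(\tr(fg^q)).
\]
Hence $\tr\circ\,\psi_e=\bar\varphi_e\circ\tr$ on $K'$. As $W_b$ is normal, we have $\tr(R_b)\subseteq\O(W_b)$. The second assertion follows because $\tr(1)$ is a unit.
\end{proof}

Assume $w\geq1$. Since $q\equiv1\pmod r$, the operator $C^e$ preserves each eigenspace of $\Gamma$ in $M_b$. Together with \eqref{eq:psi}, this shows that $\psi_e(R_b)\subseteq R_b$. It also shows that the simple quotient of Lemma \ref{lem:eigen} satisfies
\begin{equation}\label{eq:translate}
\beta C^e(fM_b)=\psi_e(fR_b)\,\beta(\omega)\qquad\text{for }f\in R_b.
\end{equation}

\subsection*{A Degree Bound}
The next lemma rests on the familiar fact that the Cartier operator divides pole orders by $p$. Compare \cite[Lemma 4.2]{AA26}.

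\begin{lemma}\label{lem:degree}
Assume $w\geq1$. There is a constant $c'\geq1$ with the following property for general $b$. If $\psi_e(R_b)\neq0$ and $f\in P_b$ is nonzero, then the ideal $\psi_e(fR_b)$ contains a nonzero element of $P_b$ of degree at most $c'(1+\frac1q\deg f)$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_s$ generate $R$ as a $P$-module. Choose a smooth projective compactification $\overline Y$ of $Y$ with a morphism to $\mathbb{P}^w$ extending $Y\to\Spec P$. Let $T$ be the pullback of the hyperplane at infinity, so that $Y=\overline Y\setminus T$. Fix $m\geq1$ such that each $g_l\omega$ has poles bounded by $mT$, and such that $\Div(\omega)\leq mT$ along the components of $T$. These properties persist for general $b$.

The ideal $\psi_e(fR_b)$ is nonzero, since it contains $\psi_e(f^qR_b)=f\psi_e(R_b)$. The elements $t^\alpha g_l$ with $0\leq\alpha_i<q$ generate $R_b$ over $R_b^q$. So $f'=\psi_e(ft^\alpha g_l)$ is nonzero for one of them.

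Put $j=\lceil\frac1q\deg f\rceil+w+m$. The form $ft^\alpha g_l\omega$ has poles bounded by $qjT$. By \eqref{eq:psi}, the form $f'\omega$ has poles bounded by $jT$, and so $f'$ has poles bounded by $(j+m)T$. The norm of $f'$ from $R_b$ to $P_b$ is therefore a nonzero polynomial of degree at most $(j+m)[\Frac R:\Frac P]$. It is divisible by $f'$ in $R_b$, so it lies in $\psi_e(fR_b)$.
\end{proof}

\begin{proposition}\label{prop:local}
Assume $w\geq1$. There is $\delta>0$ with the following property for general $b$. If $(X_b,\Delta_b)$ is $F$-pure at the generic point of $W_b$, then
\[
1\in\bar\varphi_e(f\O(W_b))
\]
for every positive multiple $e$ of $e_0$ and every nonzero $f\in P_b$ of degree at most $\delta p^e$.
\end{proposition}

\begin{proof}
The hypothesis says that $\bar\varphi_{e_0}\neq0$, so $\psi_{e_0}(R_b)\neq0$. Put $q_0=p^{e_0}$. Since $e_0\leq r$, Theorem \ref{thm:key} and \eqref{eq:translate} give
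\begin{equation}\label{eq:first}
\psi_{e_0}(f'R_b)=R_b\qquad\text{for all nonzero }f'\in P_b\text{ with }\deg f'\leq q_0/c^{r}.
\end{equation}
In particular, all iterates of $\psi_{e_0}$ are surjective on $R_b$.

Take $\delta=1/(2c'c^r)$ and $p\geq1/\delta$. We show that $\psi_e(fR_b)=R_b$. For $e=e_0$ this is \eqref{eq:first}. For $e>e_0$, Lemma \ref{lem:degree} gives a nonzero polynomial $f'\in\psi_{e-e_0}(fR_b)$ with
\[
\deg f'\leq c'(1+\delta q_0)\leq q_0/c^r.
\]
Then $\psi_e(fR_b)\supseteq\psi_{e_0}(f'R_b)=R_b$. We conclude by Lemma \ref{lem:residue}.
\end{proof}

\subsection*{The Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (2), in the setting of Notation \ref{not:local} and for closed points $y\in W_b$. The $F$-pure locus is open, so $F$-purity at $y$ implies $F$-purity at the generic point of $W_b$. Assume the latter. By Lemma \ref{lem:residue} and \eqref{eq:Ie}, each $I_e(y)$ contains the ideal of $W_b$. If $w=0$, it follows that $I_e(y)=\mathfrak{m}_y$, and we are done.

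Suppose $w\geq1$. Proposition \ref{prop:local} with $f=1$ shows that the pair is $F$-pure at $y$. The same proposition shows that the polynomials of degree at most $\delta q$ inject into $\O_{X_b,y}/I_e(y)$. Therefore
\[
a_e(y)\geq\binom{\lfloor\delta q\rfloor+w}{w}\geq\frac{\delta^w}{w!}\,q^w.
\]
Every nonzero element of $\O(W_b)$ divides a nonzero element of $P_b$, so it lies outside the image of $I_e(y)$ for large $e$. Hence the splitting prime is exactly the ideal of $W_b$.

Now let $X$ be arbitrary. The locally closed sets $W$ of Notation \ref{not:local} cover $X$, and each is open in one of the finitely many strata. So finitely many of them cover $X$, and their reductions cover $X_b$ for general $b$. Taking the smallest of the finitely many constants proves (2).

For (1), apply (2) to the open set where $(X,\Delta)$ is lc. The complement of this set is the union of the images of the divisors of negative log discrepancy on a log resolution. For general $b$ these divisors keep their log discrepancies. By \cite[Theorem 3.3]{HW02}, no point in the reduction of the complement is $F$-pure.
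\end{proof}

\section{Applications}

\subsection*{Bounded Families}
Let $S$ be a scheme of finite type over $\Z$. A \textit{family of pairs of index $r$} over $S$ is given by a flat morphism $\mathcal{X}\to S$ of finite type with geometrically integral and geometrically normal fibers, together with a relative effective Cartier divisor $\mathcal{D}$ on its smooth locus. We require that $\omega^{\otimes r}_{\mathcal{X}/S}(\mathcal{D})$ extend to a line bundle on $\mathcal{X}$. The boundary $\Delta_b$ is the closure of $\frac1r\mathcal{D}_b$.

For families in a single characteristic we use \cite[Theorem 2.11]{AA26}, in the following form. Let $W$ be a normal affine variety of dimension $w$ over $\overline{\mathbb{F}}_p$, with a separable Noether normalization. Let $g_j$ be module generators of $\O(W)$ that satisfy monic equations $Q_j$ over the polynomial ring with $Q_j'(g_j)\neq0$. Let $\Theta\geq0$ be a $\Q$-divisor and $\eta\in(0,1)$ a rational number, both with denominators prime to $p$. Let $d$ be a nonzero multiple of $\prod_jQ_j'(g_j)$ that vanishes on the support of $\Theta$. If $(W,\Theta+\eta\Div(d))$ is strongly $F$-regular, then the $F$-signature of $(W,\Theta)$ at each closed point is at least $\eta^w/(2^ww!)$.

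\begin{theorem}\label{thm:families}
Given a family of pairs of index $r$ over $S$, there is $\vare>0$ such that
\[
r_F(X_b,\Delta_b;y)=0\qquad\text{or}\qquad r_F(X_b,\Delta_b;y)\geq\vare
\]
for every closed point $b\in S$ of residue characteristic prime to $r$ and every closed point $y\in X_b$.
\end{theorem}

\begin{proof}
By Noetherian induction we may assume that $S$ is affine and integral, and it suffices to treat a dense open subset after a dominant base change of finite type. We may also assume that $\mathcal{X}$ is affine and that the line bundle is trivial. If $S$ dominates $\Spec\Z$, we embed its coordinate ring in $\C$ and apply Theorem \ref{thm:main}(1).

Suppose instead that $S$ has characteristic $p\nmid r$. Let $\varphi=\varphi_{e_0}$ be the map \eqref{eq:phi} on the geometric generic fiber. Its $F$-pure locus contains only finitely many $\varphi$-compatible subvarieties, and $\varphi$ induces a strongly $F$-regular pair on the smallest one through any given point, near that point \cite{Sch09}. So this locus is covered by finitely many locally closed affine compatible subvarieties $W$, on each of which the induced map $\bar\varphi$ corresponds to a strongly $F$-regular pair $(W,\Theta)$.

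For each $W$, choose a Noether normalization and an element $d$ as above, with $W\setminus V(d)$ \'etale over affine space. On this open set $\bar\varphi(f)=\Phi^{e_0}(af)$ for a unit $a$. By strong $F$-regularity, there are $j\geq2$ and $g\in\O(W)$ with $\bar\varphi^j(d^2g)=1$.

In \'etale coordinates, $\varphi(f)^{p^{e_0}}$ is a divided power derivative of a fixed multiple of $f$, so its formation commutes with base change. Also, $\varphi$ is determined by its values on finitely many monomials. Hence, after a dominant base change and shrinking, the following specialize to every fiber: the $F$-pure locus and its cover, the compatibility of each $W$, the formula for $\bar\varphi$, and the identity $\bar\varphi^j(d^2g)=1$.

Put $\eta=1/(p^{je_0}-1)$. The divisor $\Theta_b$ attached to $\bar\varphi$ on $W_b$ is supported in $V(d)$, and $W_b$ is smooth outside $V(d)$. The map $f\mapsto\bar\varphi^j(df)$ corresponds to $\Theta_b+\eta\Div(d)$ and sends $dg$ to $1$. So this pair is strongly $F$-regular by \cite[Theorem 3.9]{SS10}. At a closed point $y\in W_b$, the ratio $r_F(X_b,\Delta_b;y)$ is therefore the $F$-signature of $(W_b,\Theta_b)$, which is at least $\eta^w/(2^ww!)$.
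\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
By Fedder's lemma, the hypersurface $f=0$ and the pair $(\mathbb{A}^n,\Div(f))$ have the same splitting numbers, namely the colengths of $(\mathfrak{m}^{[q]}:f^{q-1})$. Apply Theorem \ref{thm:families} with $r=1$ to the space of nonzero polynomials of degree at most $m$ over $\Z$.
\end{proof}

\subsection*{Centers of $F$-Purity}

\begin{proof}[Proof of Corollary \ref{cor:centers}]
By Theorem \ref{thm:main}(2), the non-$F$-pure locus is the union of those $W_b$ at whose generic point the pair is not $F$-pure. Every $W_b$ is compatible with the maps $\varphi_e$, by Lemma \ref{lem:residue} applied near a general point of $W$.

Conversely, let $Z$ be a center of $F$-purity that meets the $F$-pure locus. Choose a general closed point $y\in Z$, and let $W$ be the smallest stratum with $y\in W_b$. As $y$ is general, $Z\subseteq W_b$. The splitting prime at $y$ contains every proper compatible ideal, so $W_b\subseteq Z$.
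\end{proof}

\subsection*{Global Case}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $(X,\Delta)$ be the affine cone over $(Y,B)$ with respect to an ample Cartier divisor $-r(K_Y+B)$. It is an lc pair \cite[Lemma 3.1]{Kol13}. Extracting the vertex gives a line bundle over $Y$ whose zero section $Y_0$ has log discrepancy $1/r$. The pair on this line bundle stays lc when the coefficient of $Y_0$ is raised to $1$, so the vertex is not an lc center.

Thus the strata of $(X,\Delta)$ are the cones over the strata of $(Y,B)$. All of them contain the vertex, so there is a unique minimal one, the cone over $Z$. By \cite[Proposition 5.3]{SS10}, the pair $(Y_b,B_b)$ is globally sharply $F$-split if and only if its cone is $F$-pure at the vertex. Away from the vertex the cone is a $\mathbb{G}_m$-bundle over $Y_b$. The result now follows from Theorem \ref{thm:main}(2).
\end{proof}

\subsection*{Existence of $F$-Pure Reductions}

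\begin{corollary}\label{cor:exist}
Let $x$ be a closed point of a complex lc pair $(X,\Delta)$, and use Notation \ref{not:local}. There is $\vare>0$ such that $(X_b,\Delta_b)$ is $F$-pure at $x_b$, with $F$-splitting ratio at least $\vare$, in each of the following cases:
\begin{enumerate}
\item for general $b$, if $k=0$;
\item for general $b$, if $w\geq1$, the summand $V_i\otimes U_i$ of \eqref{eq:decomp} containing $\omega$ has $\dim U_i=1$, and $\rank V_j\neq\rank V_i$ for all $j\neq i$;
\item for a dense set of closed points $b$, if $\Delta=0$ and $W$ has codimension at most three.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to prove $F$-purity at the generic point of $W_b$. By the proof of Lemma \ref{lem:residue}, this holds as soon as $\psi_{e_0}$ is nonzero on $\Frac R_b$.

In case (1), $\Frac R_b$ is the function field of $E_b$, on which $\psi_{e_0}$ is nonzero.

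In case (2), the rank statement of Proposition \ref{prop:factor} forces $\beta'$ to be a nonzero multiple of $\beta$. So $\beta'$ is active, and $\beta C$ factors through $\beta$ on $M_b$. Lemma \ref{lem:step}(2) gives $\beta C(M_b)=\beta(M_b)$. Iterating, we get $\beta C^{e_0}(M_b)\neq0$, and \eqref{eq:translate} applies.

In case (3) we may assume $W\neq X$. The local index one cover of $X$ is lc, its minimal lc center has the same codimension, and for general $b$ its structure sheaf contains $\O_{X_b}$ as a direct summand. So we may assume $r=1$ when proving $F$-purity. Then $\Delta_E$ is integral, hence zero, and $E$ has canonical singularities with $K_E\sim0$. Moreover $k\leq2$.

By (1) we may assume $k\geq1$. A general fiber of $Y\to\Spec R$ is then an elliptic curve, or is birational to an abelian or K3 surface. Such a variety over a number field has infinitely many ordinary reductions \cite{Ogu82,BZ09}; compare \cite[Section 3]{FT13}. Every nonempty open subset of $\Spec\Lambda$ has a point with values in a number field. Hence, for a dense set of $b$, the Cartier operator is nonzero on the top forms of the reduction of the chosen fiber. If $w=0$, this is the required statement by \eqref{eq:psi}. If $w\geq1$, it says that $\rho$ is nonzero on $\Fil^kH_b$, and so $C$ is nonzero on $M_b=R_b\omega$.
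\end{proof}

\end{document}
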